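\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,cite,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\0}{\mathbf{0}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Discontinuous phase transitions in monotone cellular automata}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

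\begin{abstract}
We prove that two-neighbour bootstrap percolation on a directed Cayley graph of $\Z^d$ of out-degree at least three has a discontinuous phase transition whenever it is subcritical. In particular, Toom's majority rule with one-sided noise has a first-order transition, and so do directed triangular bootstrap percolation and its analogues in all dimensions.
\end{abstract}

\maketitle

\section{Introduction}

When Chalupa, Leath and Reich~\cite{CLR} introduced bootstrap percolation, they found that on a regular tree the density of sites that escape infection can jump at the critical point. On $\Z^d$ the classical models have no non-trivial critical point, as was shown by Schonmann~\cite{Sch}, but many of the more general models of Bollob\'as, Smith and Uzzell~\cite{BSU} do have one. In this paper we determine the order of the transition for a natural class of these models, in every dimension.

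\begin{definition}
An \emph{update family} $\U$ is a finite collection of finite non-empty subsets of $\Z^d\setminus\{\0\}$. Starting from a set $A\subset\Z^d$ of infected sites, we repeatedly infect every site $x$ for which $x+X$ is entirely infected for some $X\in\U$. The set of sites that are eventually infected is denoted by $[A]_\U$.
\end{definition}

Let $A$ be \emph{$p$-random}, meaning that it contains each site independently with probability~$p$, and set
\[
\theta(p):=\P_p\big(\0\notin[A]_\U\big)\qquad\text{and}\qquad p_c:=\inf\{p:\theta(p)=0\}.
\]
A unit vector $u$ is \emph{stable} if no $X\in\U$ is contained in $\{x:\ip{x}{u}<0\}$, and $\U$ is \emph{subcritical} if each open hemisphere contains a non-empty open set of stable directions. Our starting point is the following theorem of Balister, Bollob\'as, Morris and Smith~\cite[Theorems~1.4 and~7.1]{BBMS}. The two-dimensional case is due to Balister, Bollob\'as, Przykucki and Smith~\cite{BBPS}.

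\begin{theorem}\label{thm:BBMS}
If\/ $\U$ is subcritical, then $p_c>0$. If some direction is not stable, then $p_c<1$.
\end{theorem}

The behaviour of these models at $p_c$ was among the problems raised in~\cite{BBPS} and~\cite{BBMS}. The most basic question is whether $\theta(p_c)=0$, and both answers occur. For oriented percolation the transition is continuous, by the method of Bezuidenhout and Grimmett~\cite{BGrim}. For the spiral model, one of the `jamming' models of Toninelli, Biroli and Fisher (see~\cite{TBF}), it was shown to be discontinuous by Toninelli and Biroli~\cite{TB}. That model is built so that its critical point coincides with that of planar oriented percolation, and the proof rests on this identity and on the anisotropy of critical oriented clusters (for which see~\cite{DTT}). No such identity is available for the models below.

Given a finite set $N\subset\Z^d\setminus\{\0\}$, let $\U(N)$ be the family of all two-element subsets of $N$. Thus a site $x$ becomes infected when two of its out-neighbours $x+v$, $v\in N$, are infected. If $N$ consists of two linearly independent vectors, then this is oriented percolation. Our main theorem says that as soon as there is a third neighbour, the transition can only be discontinuous.

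\begin{theorem}\label{thm:main}
Let $N\subset\Z^d\setminus\{\0\}$ be a finite set with $|N|\ge3$. If\/ $\U(N)$ is subcritical, then $0<p_c<1$ and
\[
\theta(p_c)>0.
\]
\end{theorem}

The sets $N$ for which $\U(N)$ is subcritical are listed in Lemma~\ref{lem:classify}. Two examples are of particular interest. The first is \emph{Toom's model}~\cite{Toom} with one-sided noise. This is the Markov chain on $\{0,1\}^{\Z^2}$ in which, at each step, every site adopts the majority state among itself and its north and east neighbours, and is then set to $0$ with probability $p$, independently of all other sites. Its space-time diagram is the model $\U(\{-e_1,-e_2,-e_3\})$ on $\Z^3$, with the infected sites playing the role of zeros (see also~\cite{Hart22}), and $\theta(p)$ is the density of ones in its upper invariant measure.

\begin{corollary}\label{cor:Toom}
There exists $0<p_c<1$ such that Toom's model with one-sided noise $p$ has an invariant measure other than the point mass on the all-zero configuration if and only if $p\le p_c$. In particular, the density of its upper invariant measure is discontinuous at $p_c$.
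\end{corollary}

Toom proved that $p_c>0$, and Hartarsky~\cite{Hart22} proved exponential decay when $p>p_c$. The simulations of Bennett and Grinstein~\cite{BenG} indicated in 1985 that the transition is of first order, but we know of no earlier proof. The corollary should be contrasted with the theorem of Bezuidenhout and Gray~\cite{BGray}, that in attractive systems the transition for survival from a single site is continuous. In Toom's model every finite set of ones disappears.

The second example is \emph{directed triangular bootstrap percolation}, which is the case $d=2$ of the next corollary. It was introduced in~\cite{BBPS} as a typical subcritical model, and studied further in~\cite{Hart21}.

\begin{corollary}\label{cor:DTBP}
Let $d\ge2$ and $N=\{e_1,\dots,e_d,-(e_1+\dots+e_d)\}$. Then the model $\U(N)$ on $\Z^d$ has $0<p_c<1$ and $\theta(p_c)>0$.
\end{corollary}

The main step of our proof is to show that at $p_c$ the probabilities of large infected structures are \emph{summable} over dyadic scales. The idea that obstacles with non-summable densities must block all directed paths comes from the work of Chayes, Pemantle and Peres~\cite{CPP} on fractal percolation. In their model the scales are independent, whereas here each large obstacle is assembled from smaller ones, so a different argument is needed. Ours is an analogue, for a growth process, of the criterion of Spitzer~\cite{Spitzer} for a random walk to drift to $-\infty$, and it uses a covering argument familiar from proofs of the ergodic theorem~\cite{KW}. The growth process itself is similar to the dual paths of Lipschitz percolation~\cite{DDGHS}.

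The proof gives no numerical lower bound on $\theta(p_c)$. It also makes essential use of the fact that two infected neighbours suffice, and it does not cover the continuous-time relative of Toom's model studied by Durrett and Gray (see~\cite{Dur}).

\section{An outline of the proof}\label{sec:outline}

Let us fix $N=\{v_1,\dots,v_D\}$, with $D\ge3$. We first reduce all of our models to a single automaton on $\Z^D$, and then describe the proof in that setting.

\begin{lemma}\label{lem:classify}
The family $\U(N)$ is subcritical if and only if either
\begin{enumerate}[label=$(\alph*)$]
\item $v_1,\dots,v_D$ are linearly independent, or
\item the solutions $\mu\in\R^D$ of $\sum_i\mu_iv_i=\0$ form a line, spanned by a vector all of whose coordinates are positive.
\end{enumerate}
\end{lemma}

\begin{proof}
A direction $u$ is stable if and only if $\ip{v_i}{u}<0$ for at most one $i$. Call $u$ \emph{generic} if $\ip{v_i}{u}\ne0$ for all $i$. Suppose that $\U(N)$ is subcritical, so that each open hemisphere contains a generic stable direction, and let $\mu$ be a non-zero solution. If $\mu$ has coordinates of both signs, set
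\[
w:=\sum_{\mu_i>0}\mu_iv_i=\sum_{\mu_i<0}|\mu_i|v_i,
\]
and choose a generic stable $u$ with $\ip{w}{u}\le0$. Each of the two sums then has a term with $\ip{v_i}{u}<0$, which is impossible. We may therefore assume that $\mu\ge0$. If $\mu_j=0$, choose a generic stable $u$ with $\ip{v_j}{u}<0$; the relation then provides a second such index, which is again impossible. Thus no non-zero solution has a zero coordinate or coordinates of both signs, and so $(a)$ or $(b)$ holds.

Conversely, if $(a)$ or $(b)$ holds, then each vector has at most one representation $\sum_i\mu_iv_i$ with $\min_i\mu_i=0$. Hence each $w\ne\0$ lies, for some $i$, outside the cone generated by the linearly independent set $\{v_j:j\ne i\}$. The directions $u$ with $\ip{w}{u}<0$ and $\ip{v_j}{u}>0$ for all $j\ne i$ then form a non-empty open set of stable directions.
\end{proof}

Corollaries~\ref{cor:Toom} and~\ref{cor:DTBP} follow from Theorem~\ref{thm:main} and this lemma. From now on we assume that $\U(N)$ is subcritical. Since $v_1$ and $v_2$ are linearly independent, some direction is not stable, and so $0<p_c<1$ by Theorem~\ref{thm:BBMS}.

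The \emph{parents} of a site $x\in\Z^D$ are $x-e_1,\dots,x-e_D$. A subset of $\Z^D$ is \emph{closed} if it contains every site that has two parents in it, and $[B]$ denotes the smallest closed set containing $B$. Each site of $[B]$ lies in the closure of a finite subset of $B$, and whether $y\in[B]$ depends only on the sites $x\in B$ with $x\le y$ (coordinatewise).

The map $\pi(x):=-\sum_ix_iv_i$ sends the parents of $x$ to the out-neighbours of $\pi(x)$, so it pulls back the $\U(N)$-closure to the closure just defined. We may therefore let $A\subset\Z^D$ be the preimage under $\pi$ of a $p$-random set, and then $\theta(p)=\P_p(\0\notin[A])$. There are two cases.
\begin{itemize}
\item In case $(a)$, the \emph{free case}, $A$ is a $p$-random subset of $\Z^D$. We set $\lambda:=(1,\dots,1)$.
\item In case $(b)$, the \emph{periodic case}, the kernel of $\pi$ is $\Z\lambda$, where $\lambda$ has positive integer coordinates, and $A$ contains each coset of $\Z\lambda$ independently with probability $p$.
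\end{itemize}
Define the \emph{time} and the \emph{position} of $x\in\R^D$ by
\[
\tau(x):=\sum_{i=1}^Dx_i\qquad\text{and}\qquad\bar x:=x-\frac{\tau(x)}{\nu}\,\lambda,\qquad\text{where }\ \nu:=\tau(\lambda).
\]
Positions lie in the space $V:=\{\tau=0\}$, which has dimension $D-1\ge2$. Writing $|\cdot|$ for the Euclidean norm, note that for each $z\in V$ and $t\in\Z$ there is a site $x$ with $\tau(x)=t$ and $|\bar x-z|\le D$. The vectors $a_i:=\bar e_i$ satisfy
\begin{equation}\label{eq:ai}
\sum_{i=1}^D\lambda_ia_i=\0,\qquad|a_i|\le\sqrt2\qquad\text{and}\qquad(a_i)_j\le-1/\nu\quad\text{for }j\ne i,
\end{equation}
and any $D-1$ of them form a basis of $V$.

In both cases the law of $A$ is translation invariant, and the restrictions of $A$ to sets with disjoint sets of positions are independent. Moreover, by Harris's inequality~\cite{Harris}, increasing events are positively correlated, as are decreasing events.

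We shall often restrict $A$ to the cylinder
\[
Z(r):=\big\{x\in\Z^D:\bar x_j\le r\text{ for every }j\big\},
\]
which contains $\{x\in\Z^D:|\bar x|\le r\}$ and is contained in $\{x:|\bar x|\le Dr\}$.

\begin{lemma}\label{lem:erosion}
The set $Z(r)$ is closed. If $s>\nu r$ is an integer, and $B\subset Z(r)$ has no site with time in $(t-s,t]$, then $[B]$ has no site with time $t$.
\end{lemma}

\begin{proof}
If $x$ has two parents in $Z(r)$, then for each $j$ one of them is $x-e_i$ with $i\ne j$, so $x\in Z(r-1/\nu)$ by~\eqref{eq:ai}. Both claims follow, since $Z(r)$ is empty when $r<0$.
\end{proof}

We can now describe the proof. A large infected region can advance in $D$ different ways, and we shall represent each of them by an infected \emph{wedge}. The useful feature of a wedge is that, when it meets a path of infected sites, its apex can follow that path. The directions in which the $i$th wedge can travel form a convex cone $\C_i\subset V$. If the interiors of these cones had a common point at $p_c$, then large infected regions would grow for ever, even at a slightly smaller density. So they do not, and it follows that every displacement crosses a tangent hyperplane of one of the cones (Section~\ref{sec:cones}).

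A wedge can travel along such a hyperplane at almost no cost, and in doing so it meets fresh randomness at all scales. If the probabilities of advancing across the hyperplane at scale $2^k$ were not summable, then it could use these chances to leave its cone (Section~\ref{sec:sum}). This step is the reason why we need $\dim V\ge2$. Finally, a site that is infected from far away is the end of a long infected path, and such a path allows one of the wedges to advance (Section~\ref{sec:paths}). The probabilities of being infected from distance $2^k$ are therefore summable, and Harris's inequality gives $\theta(p_c)>0$.

For the rest of the paper we set $p:=p_c$ and $\P:=\P_p$. Constants may depend on $N$.

\section{Wedges, and the main proposition}\label{sec:wedges}

In this section we define wedges, prove their basic properties, and state the estimate from which Theorem~\ref{thm:main} will be deduced. A \emph{path} is a finite sequence of sites, each of which is a parent of the next.

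\begin{definition}\label{def:wedge}
For $1\le i\le D$ and $x\in\Z^D$, the \emph{$i$-wedge} with apex $x$ is
\[
W_i(x):=\big\{y\in\Z^D:\tau(y)=\tau(x)\text{ and }y_j\ge x_j\text{ for every }j\ne i\big\}.
\]
Given $\Lambda\subset\R^D$, we say that \emph{$x\to_iy$ in $\Lambda$} if $\tau(y)\ge\tau(x)$ and $W_i(y)\subset[W_i(x)\cup B]$ for some finite set $B\subset A\cap\Lambda$. We omit $\Lambda$ when it is $\R^D$.
\end{definition}

This event is increasing, and depends only on the part of $A\cap\Lambda$ with time at most $\tau(y)$. If $x\to_iy$ in $\Lambda$ and $y\to_iz$ in $\Lambda'$, then $x\to_iz$ in $\Lambda\cup\Lambda'$. Let us call $z\in\Z^D$ an \emph{$i$-move} if $z_i\le0$, $\tau(z)\ge0$, and $z_j\ge0$ for every $j\ne i$.

\begin{lemma}\label{lem:wedge}
Let $1\le i\le D$ and $x\in\Z^D$.
\begin{enumerate}[label=$(\alph*)$]
\item If $z$ is an $i$-move, then $x\to_ix+z$ in $\emptyset$.
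\item If a path in $[W_i(x)\cup(A\cap\Lambda)]$ starts in $W_i(x)$ and ends at $y$, then $x\to_iy$ in $\Lambda$.
\item If $z\in V$, $\rho>0$ and $|\bar x-z-2\nu\rho a_i|\le\rho$, then $W_i(x)$ contains every site $y$ with $\tau(y)=\tau(x)$ and $|\bar y-z|\le\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $y\in W_i(x+e_i)$ and $y\ne x+e_i$, then $y_j>x_j$ for some $j\ne i$, so the parents $y-e_i$ and $y-e_j$ both lie in $W_i(x)$. Hence, for each $j\ne i$,
\begin{equation}\label{eq:wedge}
W_i(x+e_j)\subset W_i(x+e_i)\setminus\{x+e_i\}\subset[W_i(x)].
\end{equation}
Note also that $W_i(y)\subset W_i(x)$ whenever $y\in W_i(x)$. Part $(a)$ follows, since an $i$-move $z$ is the sum of an element of $W_i(\0)$ and $\tau(z)$ vectors from $\{e_j:j\ne i\}$.

For $(b)$, choose a finite $B\subset A\cap\Lambda$ such that the path lies in $[W_i(x)\cup B]$. By~\eqref{eq:wedge} and induction along the path, this closed set contains the $i$-wedge of every site of the path. For $(c)$, if $j\ne i$ then $y_j-x_j=\bar y_j-\bar x_j\ge-2\rho-2\nu\rho(a_i)_j\ge0$, by~\eqref{eq:ai}.
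\end{proof}

Set $g_i:=\lambda-(\lambda_i+1)e_i$. Its $i$th coordinate is $-1$, its other coordinates are at least $1$, and $\tau(g_i)\ge D-2\ge1$. Therefore
\begin{equation}\label{eq:round}
z+mg_i\ \text{ is an $i$-move, for all $z\in\Z^D$ and all integers $m\ge\|z\|_1$.}
\end{equation}

Given a unit vector $u\in V$ and $\gamma,K,\ell>0$, let $G_{i,u}(\gamma,K,\ell)$ be the event that there is a site $y$ with
\[
|\bar y|\le K\ell,\qquad\ip{u}{\bar y}\ge\gamma\ell\qquad\text{and}\qquad\0\to_iy\ \text{ in }\ \{x:|\bar x|\le K\ell\}.
\]
We emphasize that there is no upper bound on the time of $y$. Let us call a sequence of events, indexed by $\ell\in\{1,2,4,8,\dots\}$, \emph{rare} if the sum of their probabilities is finite.

\begin{prop}\label{prop:main}
There exist $0<c_0\le1$ and a finite set $\W$ of pairs $(i,u)$, where $1\le i\le D$ and $u\in V$ is a unit vector, such that
\begin{equation}\label{eq:span}
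\max_{(i,u)\in\W}\ip{u}{v}\ge c_0|v|\qquad\text{for every }v\in V,
\end{equation}
and such that the events $G_{i,u}(\gamma,K,\ell)$ are rare for each $(i,u)\in\W$ and all $\gamma,K>0$.
\end{prop}

We prove the proposition in Sections~\ref{sec:cones} and~\ref{sec:sum}, after showing that it implies the theorem.

\section{Infection from far away}\label{sec:paths}

Throughout this section $\ell$ is a large power of $2$, and
\[
I:=[A\cap Z(2\ell)]\subset Z(2\ell).
\]
An \emph{excursion} is a path contained in $I$. If it goes from $y'$ to $y$, then its \emph{displacement} is $|\bar y-\bar y'|$. Our aim is to show that the events
\[
E(\ell):=\big\{\text{some excursion starts outside $Z(\ell)$ and ends at $\0$}\big\}
\]
are rare. We begin with excursions that start at a prescribed time. Let $F_t(\eps,\ell)$ be the event that some excursion of displacement at least $\eps\ell$ starts at time $t$.

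\begin{lemma}\label{lem:F}
For each $\eps>0$ and $t\in\Z$, the events $F_t(\eps,\ell)$ are rare.
\end{lemma}

\begin{proof}
Set $\rho:=c_0\eps\ell/(10\nu)$, and cover the positions of $Z(2\ell)$ by balls of radius $\rho$, whose number is bounded independently of $\ell$. If $F_t(\eps,\ell)$ holds then, by~\eqref{eq:span}, there are a centre $z$ of one of the balls, a pair $(i,u)\in\W$, and an excursion from $y'$ to $y$, with
\[
\tau(y')=t,\qquad|\bar y'-z|\le\rho\qquad\text{and}\qquad\ip{u}{\bar y-\bar y'}\ge c_0\eps\ell.
\]
Let $x$ be a site, depending only on $z$ and $i$, with $\tau(x)=t$ and $|\bar x-z-2\nu\rho a_i|\le\rho$. By Lemma~\ref{lem:wedge} we have $y'\in W_i(x)$, and hence $x\to_iy$ in $Z(2\ell)$. Since $|\bar y'-\bar x|\le5\nu\rho$, we also have $\ip{u}{\bar y-\bar x}\ge c_0\eps\ell/2$. Thus the translate by $x$ of $G_{i,u}(c_0\eps/2,K,\ell)$ holds, for some $K$ that does not depend on $\ell$. The lemma now follows from Proposition~\ref{prop:main} and the union bound.
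\end{proof}

This will suffice in the periodic case. In the free case there is a further difficulty: the infection might travel quickly, long ago, and then linger near the time axis. We shall show that if an infection can linger for a time $T$, then so can a wedge, which may then use any excursion that starts in that period.

Suppose that we are in the free case, so $\nu=D$, and set $\eps:=c_0/(56D^2)$. Let $S$ be the set of sites of $Z(\eps\ell)$ with time $0$, and let $R(t)$ be the event that there is a path from time $0$ to time $t$ contained in
\[
Z(\eps\ell)\cap\big[S\cup\big(A\cap Z(2\ell)\cap\{\tau>0\}\big)\big].
\]
This event is increasing, and depends only on the part of $A$ with time in $(0,t]$. We have $\P(R(0))=1$, and $\P(R(t))\to0$ as $t\to\infty$, by Lemma~\ref{lem:erosion} and since $p<1$. Let $T=T(\ell)$ be the least positive multiple of $D$ such that $\P(R(T))\le1/2$. Let $H(\ell)$ be the event that some excursion of displacement at least $\ell/2$ lies within the time interval $[0,T]$.

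\begin{lemma}\label{lem:H}
In the free case, the events $H(\ell)$ are rare.
\end{lemma}

\begin{proof}
Set $\rho:=2D\eps\ell$, and cover the positions of $Z(2\ell)$ by boundedly many balls of radius $\rho$. Fix a centre $z$ and a pair $(i,u)\in\W$, and let $H'$ be the increasing event that there is an excursion from some $y'$ to some $y$ with
\[
0\le\tau(y')\le T,\qquad|\bar y'-z|\le\rho\qquad\text{and}\qquad\ip{u}{\bar y-\bar y'}\ge c_0\ell/2.
\]
By~\eqref{eq:span}, it is enough to bound $\P(H')$. Choose sites $b$ and $x$, both with time $0$, such that
\[
|\bar b-z-2\nu\rho a_i|\le D\qquad\text{and}\qquad|\bar x-\bar b-2\nu\rho a_i|\le D.
\]
Then $b+S\subset W_i(x)$, by Lemma~\ref{lem:wedge}$(c)$. Let $R'$ be the translate of $R(T-D)$ by $b$, so $\P(R')>1/2$ by the choice of $T$.

Suppose that $R'$ and $H'$ both hold, and extend the path given by $R'$ by $D$ steps in a direction $e_j$ with $j\ne i$. By parts $(a)$ and $(b)$ of Lemma~\ref{lem:wedge}, for each $0\le t\le T$ we obtain a site $x^t$ with time $t$ such that $x\to_ix^t$ in $b+Z(2\ell)$ and
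\[
|\bar x^t-z-2\nu\rho a_i|\le D\eps\ell+3D\le\rho.
\]
Taking $t=\tau(y')$, we have $y'\in W_i(x^t)$, and therefore $x^t\to_iy$ in $Z(2\ell)$. Moreover $|\bar y'-\bar x|\le7\nu\rho=c_0\ell/4$. Thus the translate by $x$ of $G_{i,u}(c_0/4,K,\ell)$ holds, for some $K$ that does not depend on $\ell$. By Harris's inequality,
\[
\P(H')\le2\,\P(H'\cap R')\le2\,\P\big(G_{i,u}(c_0/4,K,\ell)\big),
\]
and the lemma follows from Proposition~\ref{prop:main}.
\end{proof}

\begin{lemma}\label{lem:E}
The events $E(\ell)$ are rare.
\end{lemma}

\begin{proof}
In the periodic case $I$ is invariant under translation by $\lambda$, so $E(\ell)$ implies $F_t(1,\ell)$ for some $0\le t<\nu$, and we are done by Lemma~\ref{lem:F}. In the free case, we shall prove that
\begin{equation}\label{eq:E}
\P\big(E(\ell)\big)\le2\,\P\big(F_0(\eps/2,\ell)\big)+2\,\P\big(H(\ell)\big),
\end{equation}
which suffices by Lemmas~\ref{lem:F} and~\ref{lem:H}.

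For $m\ge1$, let $R_m$ be the translate of $R(T)$ by $-(mT/D)\lambda$. It has probability at most $1/2$, and depends only on the part of $A$ in the \emph{$m$th window} of times $(-mT,-(m-1)T]$. Say that $m\ge0$ is \emph{quiet} if there is an excursion from time $-mT$ to $\0$, and every such excursion stays in $Z(\eps\ell)$.

We claim that if $m\ge1$ is quiet, then $R_m$ holds. Indeed, let $L$ be the set of sites from which there is an excursion to $\0$. Every site of $L$ with time $-mT$ lies in $Z(\eps\ell)$, and every later site of $L$ either belongs to $A\cap Z(2\ell)$ or has two parents in $L$. By induction on time, every site of $L$ with time at least $-mT$ therefore lies in the closure that appears in the definition of $R_m$. The first $T$ steps of an excursion from time $-mT$ to $\0$ now provide the required path.

Suppose that $E(\ell)$ holds, so that $0$ is quiet. By Lemma~\ref{lem:erosion}, almost surely some negative time is not the time of any site of $I$, so there is a least $j\ge1$ that is not quiet. The events $R_1,\dots,R_{j-1}$ all hold, and there are two possibilities.

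Suppose first that some excursion from time $-jT$ to $\0$ leaves $Z(\eps\ell)$. Then one of its initial segments has displacement at least $\eps\ell/2$. Let $\sigma_j$ be the earliest time at which an excursion of displacement at least $\eps\ell/2$ that starts at time $-jT$ can end. Thus $\sigma_j$ lies in the $m$th window for some $1\le m\le j$. For given $j$ and $m$, this event depends only on the part of $A$ with time at most $-(m-1)T$, so it is independent of $R_1,\dots,R_{m-1}$. Its probability is $f_{j-m}$, where
\[
f_s:=\P\big(sT<\sigma_0\le(s+1)T\big)\qquad\text{and}\qquad\sum_{s\ge0}f_s=\P\big(F_0(\eps/2,\ell)\big).
\]
Hence the first possibility has probability at most
\[
\sum_{m\ge1}\sum_{j\ge m}2^{-(m-1)}f_{j-m}=2\,\P\big(F_0(\eps/2,\ell)\big).
\]

Otherwise there is no excursion from time $-jT$ to $\0$. The excursion given by $E(\ell)$ then starts in the $m$th window for some $1\le m\le j$. Since $m-1$ is quiet, it is in $Z(\eps\ell)$ at time $-(m-1)T$, so its part in the $m$th window has displacement at least $\ell/2$. The existence of such an excursion in the $m$th window has probability at most $\P(H(\ell))$, and is independent of $R_1,\dots,R_{m-1}$. Summing over $m$ gives the second term in~\eqref{eq:E}.
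\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We saw in Section~\ref{sec:outline} that $0<p_c<1$. Suppose that $\0$ lies in $[A\cap Z(2\ell)]$ but not in $[A\cap Z(\ell)]$. Then $E(\ell)$ holds, since otherwise the infection of $\0$ would use only sites of $Z(\ell)$. By Harris's inequality, it follows that
\[
\theta(p_c)\ge\P\big(\0\notin[A\cap Z(2^{k_0})]\big)\prod_{k\ge k_0}\Big(1-\P\big(E(2^k)\big)\Big)
\]
for every $k_0$. If $k_0$ is large, then the product is positive by Lemma~\ref{lem:E}. The first factor is positive by Lemma~\ref{lem:erosion}, since $\0\notin[A\cap Z(2^{k_0})]$ whenever $A$ avoids a certain finite set.
\end{proof}

\section{Attainable directions}\label{sec:cones}

In this section we construct the set $\W$ of Proposition~\ref{prop:main}. In the following definition we require a wedge to travel at some density strictly below $p=p_c$. This is how we shall exploit the definition of $p_c$.

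\begin{definition}\label{def:attain}
A vector $w\in\R^D$ is \emph{$i$-attainable} if there exists $0<p'<p$ with the following property. For each $\eta>0$ there exists $c>0$ such that, for every sufficiently large real $n$, some site $y$ with $|y-nw|\le\eta n$ satisfies
\[
\P_{p'}\big(\0\to_iy\text{ in the $\eta n$-neighbourhood of the segment $[\0,nw]$}\big)\ge1-e^{-cn}.
\]
We write $\C_i\subset V$ for the closure of the set of positions of $i$-attainable vectors.
\end{definition}

By monotonicity, $p'$ may be replaced by any larger density. Note that every $i$-attainable vector has non-negative time.

\begin{lemma}\label{lem:cone}
The $i$-attainable vectors form a convex cone. In particular, $\C_i$ is a closed convex cone, and each of its interior points is the position of an $i$-attainable vector.
\end{lemma}

\begin{proof}
The definition is invariant under multiplication by positive scalars. Let $w$ and $w'$ be $i$-attainable, fix a large integer $m$ and a small $\eta'>0$, and let $y$ and $y'$ be the corresponding sites for the parameters $\eta'$ and $n/m$. Alternate translates of the two events, $m$ times each, to travel from $\0$ to $m(y+y')$. One of them fails with probability at most $2me^{-cn/m}$. The endpoint is within distance $2\eta'n$ of $n(w+w')$, and the sites used are within distance $O(\eta'n+n/m)$ of the segment $[\0,n(w+w')]$. Hence $w+w'$ is $i$-attainable. The last assertion holds because a convex set contains the interior of its closure.
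\end{proof}

The next lemma is our only means of producing non-trivial elements of $\C_i$.

\begin{lemma}\label{lem:walk}
Let $\phi\colon\R^D\to\R$ be linear, with $\phi(\lambda)=0$, let $M>0$, and let $\Lambda$ be a finite subset of $\{0<\phi\le M\}$. Suppose that $X$ is a random site, determined by $A\cap\Lambda$, such that we always have $\phi(X)=M$ and $\0\to_iX$ in $\Lambda$. Then $\Ex_p\bar X\in\C_i$.
\end{lemma}

\begin{proof}
Let $0<p'<p$ and $w:=\Ex_{p'}X$. Define $Y_0:=\0$ and $Y_{m+1}:=Y_m+X(A-Y_m)$. The $m$th increment depends on $A$ only in the slab $\{(m-1)M<\phi\le mM\}$, and distinct slabs have disjoint sets of positions. The increments are therefore independent copies of $X$, and $\0\to_iY_m$ for every $m$.

Given $\eta'>0$, Hoeffding's inequality implies that $|Y_m-mw|\le\eta'n$ for all $m\le n$, except with probability exponentially small in $n$. On this event, by~\eqref{eq:round}, one more $i$-move takes us from $Y_{\lfloor n\rfloor}$ to a deterministic site within distance $O(\eta'n)$ of $nw$. Hence $w$ is $i$-attainable. Now let $p'\to p$, noting that $\Ex_{p'}X$ is a polynomial in $p'$.
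\end{proof}

\begin{lemma}\label{lem:interior}
The interior of\/ $\C_i$ contains $-a_i$, and contains $a_j$ for every $j\ne i$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:wedge}$(a)$, the cone $\C_i$ contains the basis $\{a_j:j\ne i\}$ of $V$. By~\eqref{eq:ai}, the vector $-a_i$ has positive coefficients in this basis, so it is an interior point.

Given $j\ne i$, choose $k\notin\{i,j\}$, and set $\phi(x):=\lambda_kx_j-\lambda_jx_k$ and $\Lambda:=\{e_i+e_j\}$. Let $X:=e_i+e_j$ if this site is in $A$, and $X:=e_j$ otherwise. By Lemmas~\ref{lem:wedge} and~\ref{lem:walk}, we have $a_j+pa_i\in\C_i$. Adding the interior point $-pa_i$, we see that $a_j$ is an interior point.
\end{proof}

We now show that the cones cannot be too large.

\begin{lemma}\label{lem:growth}
The interiors of\/ $\C_1,\dots,\C_D$ have no point in common.
\end{lemma}

\begin{proof}
Suppose that $w$ is a common point. We shall find $p'<p$ with $\theta(p')=0$, which contradicts the definition of $p=p_c$. In the free case the set of common points is convex and invariant under permutations of the coordinates, so by averaging we may assume that $w=\0$.

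If $\kappa>0$ is small then, for each $i$, the vector $w+\kappa a_i$ is the position of an $i$-attainable vector. By~\eqref{eq:ai}, there therefore exist $0<p'<p$, $c>0$ and $C\ge|w|+1$, and for each large $n$ sites $y^1,\dots,y^D$, such that
\begin{equation}\label{eq:yi}
\bar y^i_j\le nw_j-cn\ \text{ for }j\ne i,\qquad\tau(y^i)\le Cn\qquad\text{and}\qquad\P_{p'}(\0\to_iy^i)\ge1-e^{-cn}.
\end{equation}
In the free case we may assume, by symmetry, that the $y^i$ all have the same time $t(n)$.

For $z\in V$, define $Q(z,r):=\{x\in\Z^D:\bar x_j\ge z_j-r\text{ for every }j\}$. Let $y\in Q(z+nw,2Cn+cn)$. Choose $i$ such that $\bar y_i\ge z_i+nw_i$, which is possible because the coordinates of a vector in $V$ sum to zero, and set $x:=y-y^i$. We claim that
\begin{equation}\label{eq:inside}
\{x'\in W_i(x):x'\le y\}\subset Q(z,2Cn).
\end{equation}
Indeed, if $x'$ belongs to the left-hand side and $j\ne i$, then $\bar x'_j\ge\bar y_j-\bar y^i_j\ge z_j-2Cn$ by~\eqref{eq:yi}. Moreover, $y-x'$ is a non-negative vector with time at most $Cn$, so $\bar x'_i\ge\bar y_i-Cn\ge z_i-2Cn$. It follows from~\eqref{eq:inside} that if $x\to_iy$, then $y$ is in the closure of the union of $A$ with the set of sites of $Q(z,2Cn)$ that have time $\tau(y)-\tau(y^i)$.

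Now let $n_0$ be large, let $z_0:=\0$, and define
\[
n_{m+1}:=\Big(1+\frac{c}{2C}\Big)n_m\qquad\text{and}\qquad z_{m+1}:=z_m+n_mw.
\]
In the periodic case, let $Q_m:=Q(z_m,2Cn_m)$. In the free case, let $Q_m$ consist of the sites of this set with time $t(n_0)+\dots+t(n_{m-1})$. In either case $Q_{m+1}$ has $O(n_m^{D-1})$ sites modulo $\lambda$, so by the union bound
\[
\P_{p'}\big(Q_{m+1}\not\subset[Q_m\cup A]\big)=O\big(n_m^{D-1}e^{-cn_m}\big).
\]
The sum of these probabilities is less than $1$ if $n_0$ is large enough. Since $Q_0\subset A$ with positive probability, Harris's inequality shows that with positive probability $Q_m\subset[A]$ for every $m$.

The translations with time $0$ act ergodically, so almost surely there is a site $b$ with $\tau(b)=0$ such that $b+Q_m\subset[A]$ for every $m$. Choose sites $s_m\in Q_m$ with $|\bar s_m-z_m|\le D$. Then $s_m\in b+Q_m$ for all large $m$, and hence $\theta(p')=\P_{p'}(s_m\notin[A])\to0$, as required.
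\end{proof}

Let us call a pair $(i,u)$, where $u\in V$ is a unit vector, \emph{tangent} if $\ip{u}{v}\le0$ for every $v\in\C_i$, with equality for some non-zero $v\in\C_i$.

\begin{lemma}\label{lem:span}
There exist $0<c_0\le1$ and a finite set $\W$ of tangent pairs satisfying~\eqref{eq:span}.
\end{lemma}

\begin{proof}
We first show that no non-zero $v\in V$ lies in every $\C_i$. By~\eqref{eq:ai}, there exists $k$ such that $v$ is a non-negative combination of $\{a_j:j\ne k\}$. By Lemma~\ref{lem:interior}, $v$ is then an interior point of $\C_k$, and so is $v+\kappa a_k$ for small $\kappa>0$. If $i\ne k$ and $v\in\C_i$, then $v+\kappa a_k$ is also an interior point of $\C_i$, since $a_k$ is. By Lemma~\ref{lem:growth}, there must therefore exist $i$ with $v\notin\C_i$.

Since $\dim V\ge2$, we can choose an interior point $v'$ of this cone $\C_i$ that is not a multiple of $v$. The segment from $v'$ to $v$ meets the boundary of $\C_i$ at a non-zero point. If $u$ is the outer unit normal of a supporting hyperplane at that point, then $(i,u)$ is tangent and $\ip{u}{v'}<0$, so $\ip{u}{v}>0$. The lemma follows by the compactness of the unit sphere of $V$.
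\end{proof}

\section{Travelling along a tangent}\label{sec:sum}

To complete the proof of Proposition~\ref{prop:main}, it remains to show that the events $G_{i,u}(\gamma,K,\ell)$ are rare for every tangent pair $(i,u)$. Let us fix such a pair, and a non-zero $\xi\in\C_i$ with $\ip{u}{\xi}=0$. We write $\to$ for $\to_i$, and $u(x)$ for $\ip{u}{\bar x}$.

We need a coordinate that measures progress in the direction $\xi$. Since $-a_i$ is an interior point of $\C_i$, we have $\ip{u}{a_i}>0$, so $\xi$ is not in the span of $\lambda$ and $e_i$. There is therefore a linear map $\phi\colon\R^D\to\R$ with
\[
\phi(\lambda)=\phi(e_i)=0,\qquad\phi(\xi)>0\qquad\text{and}\qquad\phi(\Z^D)=\Z.
\]
Since $\phi(g_i)=0$, it follows from~\eqref{eq:round} that there is an $i$-move $f$ with $\phi(f)=1$ and $\tau(f)\ge1$. The first lemma says that a wedge can make progress while losing very little in the direction $u$.

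\begin{lemma}\label{lem:bridge}
For each $\delta>0$ there exists $c>0$ such that the following holds for every large integer $L$. There are a site $b(L)$ and a finite set $\Lambda(L)\subset\{0<\phi\le L\}\cap\{\tau>0\}$ with
\[
\phi(b(L))=L,\qquad u(b(L))\ge-\delta L\qquad\text{and}\qquad\P\big(\0\to b(L)\text{ in }\Lambda(L)\big)\ge1-e^{-cL}.
\]
\end{lemma}

\begin{proof}
Since $\xi\in\C_i$, there is an $i$-attainable vector $w$ with $\phi(w)=1$ and $u(w)\ge-\delta/2$. Fix $0<\eta\ll\zeta\ll\delta$, and set $s:=\lceil\zeta L\rceil$ and $n:=L-2s$. Let $y$ be the site given by Definition~\ref{def:attain} for $w$, $\eta$ and $n$. Move from $\0$ to $sf$, and then use the translate of the event in that definition to travel to $sf+y$.

On the segment from $sf$ to $sf+nw$ we have $s\le\phi\le L-s$ and $\tau\ge s$. We may therefore take $\Lambda(L)$ to be the set of sites within distance $\eta n$ of this segment. Since $L-2s\le\phi(sf+y)\le L$, at most $2s$ further moves $f$ take us to a site $b(L)$ with $\phi(b(L))=L$. Finally, $u(b(L))\ge n\,u(w)-O(\zeta L)\ge-\delta L$.
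\end{proof}

We call the event in Lemma~\ref{lem:bridge}, or any translate of it, a \emph{bridge} of length $L$. Now, for $\alpha>0$, let $J_\alpha(M)$ be the event that there is a site $y$ with
\[
\phi(y)=M,\qquad u(y)\ge\alpha M\qquad\text{and}\qquad\0\to y\ \text{ in }\ \{0<\phi\le M\}.
\]
The following lemma is the key to the proof.

\begin{lemma}\label{lem:J}
For every $\alpha>0$ we have $\sum_{k\ge0}\P\big(J_\alpha(2^k)\big)<\infty$.
\end{lemma}

\begin{proof}
Suppose that the sum diverges. We shall construct a random site $X$ as in Lemma~\ref{lem:walk} with $\Ex\,u(X)>0$, which is impossible because $(i,u)$ is tangent.

For each $k$, let $J_k$ be the event obtained from $J_\alpha(2^k)$ by restricting both $y$ and the sites of $A$ that are used to a ball about $\0$. Choose the balls so large that $q_k:=\P(J_k)$ still satisfies $\sum_kq_k=\infty$. Set $\delta:=\alpha/20$, and choose $L=2^{k_0}$ so large that Lemma~\ref{lem:bridge} applies and $e^{-cL}|u(f)|\le\delta$. Then choose $k_1\ge k_0$ such that
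\begin{equation}\label{eq:k1}
\prod_{k=k_0}^{k_1}(1-q_k)\le\frac12.
\end{equation}

We define random sites $X_n$, for $n\in\{0,L,2L,\dots\}$, recursively. Set $X_0:=\0$. For $n>0$, let $X_n$ maximize $u$ among the following candidates, with ties broken by a fixed rule.
\begin{itemize}
\item The site $X_{n-L}+b(L)$ if the bridge of length $L$ from $X_{n-L}$ occurs, and the site $X_{n-L}+Lf$ otherwise.
\item For each $k_0\le k\le k_1$ such that $2^k\le n$ and the translate of $J_k$ by $X_{n-2^k}$ occurs, the endpoints provided by that event.
\end{itemize}
By induction, $\phi(X_n)=n$, and there is a deterministic finite set $\Lambda_n\subset\{0<\phi\le n\}$ such that $X_n$ is determined by $A\cap\Lambda_n$ and $\0\to X_n$ in $\Lambda_n$. In particular, $X_n$ is measurable with respect to the $\sigma$-algebra $\F_n$ generated by $A\cap\{\phi\le n\}$, which is independent of $A\cap\{\phi>n\}$.

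Let $\Delta_n:=\max\{u(X_{n-L})-u(X_n),0\}$ be the loss at step $n$. Considering the first candidate, we have
\begin{equation}\label{eq:loss}
\Ex\,\Delta_n\le\delta L+e^{-cL}|u(f)|L\le2\delta L.
\end{equation}
The sequence
\[
U_n:=u(X_n)+\Delta_L+\Delta_{2L}+\dots+\Delta_n
\]
is non-decreasing, and $U_0=0$.

For $k_0\le k\le k_1$, let $J_{n,k}$ be the event that the translate of $J_k$ by $X_{n+2^k}$ occurs. This event belongs to $\F_{n+2^{k+1}}$, and its conditional probability given $\F_{n+2^k}$ is $q_k$. Say that $n$ is \emph{good} if $J_{n,k}$ holds for some such $k$. By~\eqref{eq:k1}, each $n$ is good with probability at least $1/2$. Moreover, if $J_{n,k}$ holds then
\begin{equation}\label{eq:gain}
U_{n+2^{k+1}}-U_n\ge U_{n+2^{k+1}}-U_{n+2^k}\ge\alpha2^k.
\end{equation}

Set $M:=2^{k_1+1}$. We cover the good elements of $\{0,L,\dots,M-L\}$ by disjoint intervals as follows. Take the least good $n$ that is not yet covered, choose $k$ such that $J_{n,k}$ holds, add the interval $[n,n+2^{k+1})$, and repeat. These intervals lie in $[0,2M)$, and their total length is at least $L$ times the number of good elements. By~\eqref{eq:gain}, $U$ increases across each interval by at least $\alpha/2$ times its length. Since $U$ is non-decreasing, it follows that
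\[
\Ex\,U_{2M}\ge\frac\alpha2\cdot L\cdot\frac{M}{2L}=\frac{\alpha M}{4}.
\]
Together with~\eqref{eq:loss}, this gives $\Ex\,u(X_{2M})\ge\alpha M/4-4\delta M>0$. But $\Ex\,\bar X_{2M}\in\C_i$ by Lemma~\ref{lem:walk}, and $u$ is non-positive on $\C_i$. This is the desired contradiction.
\end{proof}

To finish, we place the event $G_{i,u}$ between two bridges, so that everything it depends on lies inside a slab.

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Let $c_0$ and $\W$ be given by Lemma~\ref{lem:span}, let $(i,u)\in\W$, and let $\gamma,K>0$. Choose a power of two $K'\ge2$ such that $|\phi(x)|\le K'\ell/2$ whenever $|\bar x|\le K\ell$; this is possible because $\phi(x)=\phi(\bar x)$. Let $\ell$ be a large power of $2$, and set
\[
L:=K'\ell,\qquad\delta:=\frac{\gamma}{5K'}\qquad\text{and}\qquad\alpha:=\frac{\gamma}{4K'}.
\]
Apply Lemma~\ref{lem:bridge} with this $\delta$, and let $G$ be the translate of $G_{i,u}(\gamma,K,\ell)$ by $b(L)$. When $G$ holds, let $y$ be an endpoint provided by $G$ with the least possible time, with ties broken by a fixed rule. Both $y$ and the sites of $A$ used by $G$ lie in $\{L/2\le\phi\le3L/2\}$.

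Consider the bridge of length $L$ from $\0$, and the bridge of length $2L-\phi(y)\in[L/2,3L/2]$ from $y$. If $G$ holds and both bridges occur, then $\0\to y'$ in $\{0<\phi\le2L\}$ for a site $y'$ with $\phi(y')=2L$ and
\[
u(y')\ge\gamma\ell-\frac{5\delta L}{2}=\alpha\cdot2L.
\]
That is, $J_\alpha(2L)$ holds.

The first bridge fails with probability at most $e^{-cL}$. In the free case, the event that a given site is chosen as $y$ depends only on the part of $A$ up to the time of that site, whereas the bridge from that site depends only on later times. The probability that $G$ holds and the second bridge fails is therefore at most $e^{-cL/2}$. In the periodic case, the second bridge depends on $y$ only through $\bar y$, which takes $O(\ell^{D-1})$ values, and we use the union bound. In either case,
\[
\P\big(G_{i,u}(\gamma,K,\ell)\big)\le\P\big(J_\alpha(2K'\ell)\big)+O\big(\ell^{D-1}e^{-c\ell}\big).
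\]
By Lemma~\ref{lem:J}, the right-hand side is summable over $\ell\in\{1,2,4,\dots\}$. This proves the proposition, and hence completes the proof of Theorem~\ref{thm:main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBMS}
P.~Balister, B.~Bollob\'as, R.~Morris and P.~Smith, \emph{Subcritical monotone cellular automata}, arXiv:2203.01917.

\bibitem{BBPS}
P.~Balister, B.~Bollob\'as, M.~Przykucki and P.~Smith, \emph{Subcritical $\U$-bootstrap percolation models have non-trivial phase transitions}, Trans. Amer. Math. Soc. \textbf{368} (2016), 7385--7411.

\bibitem{BenG}
C.H.~Bennett and G.~Grinstein, \emph{Role of irreversibility in stabilizing complex and nonergodic behavior in locally interacting discrete systems}, Phys. Rev. Lett. \textbf{55} (1985), 657--660.

\bibitem{BGray}
C.~Bezuidenhout and L.~Gray, \emph{Critical attractive spin systems}, Ann. Probab. \textbf{22} (1994), 1160--1194.

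\bibitem{BGrim}
C.~Bezuidenhout and G.~Grimmett, \emph{The critical contact process dies out}, Ann. Probab. \textbf{18} (1990), 1462--1482.

\bibitem{BSU}
B.~Bollob\'as, P.~Smith and A.~Uzzell, \emph{Monotone cellular automata in a random environment}, Combin. Probab. Comput. \textbf{24} (2015), 687--722.

\bibitem{CLR}
J.~Chalupa, P.L.~Leath and G.R.~Reich, \emph{Bootstrap percolation on a Bethe lattice}, J. Phys. C \textbf{12} (1979), L31--L35.

\bibitem{CPP}
L.~Chayes, R.~Pemantle and Y.~Peres, \emph{No directed fractal percolation in zero area}, J. Stat. Phys. \textbf{88} (1997), 1353--1362.

\bibitem{DDGHS}
N.~Dirr, P.W.~Dondl, G.R.~Grimmett, A.E.~Holroyd and M.~Scheutzow, \emph{Lipschitz percolation}, Electron. Commun. Probab. \textbf{15} (2010), 14--21.

\bibitem{DTT}
H.~Duminil-Copin, V.~Tassion and A.~Teixeira, \emph{The box-crossing property for critical two-dimensional oriented percolation}, Probab. Theory Related Fields \textbf{171} (2018), 685--708.

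\bibitem{Dur}
R.~Durrett, \emph{Some peculiar properties of a particle system with sexual reproduction}, in: Stochastic Spatial Processes, Lecture Notes in Math. \textbf{1212}, Springer, 1986.

\bibitem{Harris}
T.E.~Harris, \emph{A lower bound for the critical probability in a certain percolation process}, Proc. Cambridge Philos. Soc. \textbf{56} (1960), 13--20.

\bibitem{Hart21}
I.~Hartarsky, \emph{$\U$-bootstrap percolation: critical probability, exponential decay and applications}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{57} (2021), 1255--1280.

\bibitem{Hart22}
I.~Hartarsky, \emph{Bootstrap percolation, probabilistic cellular automata and sharpness}, J. Stat. Phys. \textbf{187} (2022), arXiv:2112.01778.

\bibitem{KW}
Y.~Katznelson and B.~Weiss, \emph{A simple proof of some ergodic theorems}, Israel J. Math. \textbf{42} (1982), 291--296.

\bibitem{Sch}
R.~Schonmann, \emph{On the behavior of some cellular automata related to bootstrap percolation}, Ann. Probab. \textbf{20} (1992), 174--193.

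\bibitem{Spitzer}
F.~Spitzer, \emph{A combinatorial lemma and its application to probability theory}, Trans. Amer. Math. Soc. \textbf{82} (1956), 323--339.

\bibitem{TB}
C.~Toninelli and G.~Biroli, \emph{A new class of cellular automata with a discontinuous glass transition}, J. Stat. Phys. \textbf{130} (2008), 83--112.

\bibitem{TBF}
C.~Toninelli, G.~Biroli and D.S.~Fisher, \emph{Jamming percolation and glass transitions in lattice models}, Phys. Rev. Lett. \textbf{96} (2006), 035702.

\bibitem{Toom}
A.L.~Toom, \emph{Stable and attractive trajectories in multicomponent systems}, in: Multicomponent Random Systems, Dekker, New York, 1980, 549--575.

\end{thebibliography}

\end{document}
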